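\documentclass[11pt]{article}

\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\1}{\mathbf 1}
\newcommand{\ee}{\mathrm e}
\newcommand{\be}{\mathbf e}
\newcommand{\bu}{\mathbf u}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}

\title{Fuglede's conjecture fails for smooth perturbations of the cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fuglede's conjecture is true for convex bodies. We prove that, in every
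dimension $d\ge6$, both of its directions fail for images of the unit cube
under diffeomorphisms arbitrarily $C^\infty$-close to the identity. In
particular, the conjecture is false for star-shaped Lipschitz domains. The
proof identifies tiling and spectrality, for a family of deformed cubes, with
the solvability of two dual systems of difference equations.
\end{abstract}

\noindent\textbf{Keywords.}
Fuglede's conjecture, spectral sets, translational tilings, convex bodies,
star-shaped domains, weak tilings.

\medskip
\noindent\textbf{2020 Mathematics Subject Classification.}
Primary 42B10, 52C22; Secondary 42C05, 52A30.

\section{Introduction}\label{sec:introduction}

Write $\ee(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$ and
$e_\lambda(z)=\ee(\lambda\cdot z)$. Let $\Omega\subset\R^d$ be bounded and
measurable, with positive measure. A \emph{spectrum} of $\Omega$ is a set
$\Lambda\subset\R^d$ for which $\{e_\lambda:\lambda\in\Lambda\}$ is an
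orthogonal basis of $L^2(\Omega)$, and $\Omega$ is \emph{spectral} when it has
a spectrum. We say that $\Omega$ \emph{tiles} when some countable set
$T\subset\R^d$ satisfies
\[
   \sum_{t\in T}\1_\Omega(z-t)=1
   \qquad\text{for almost every }z\in\R^d.
\]

Fuglede \cite{fuglede} conjectured that these two properties are equivalent.
His starting point was Segal's problem on commuting self-adjoint realizations
of the partial derivatives. On a sufficiently regular connected domain, he
showed that such realizations exist exactly when the domain is spectral. For
arbitrary measurable sets the conjecture is false. Tao \cite{tao} found a
spectral set that does not tile, and Kolountzakis and Matolcsi
\cite{km-tiles} found a tile with no spectrum. Examples of both kinds were
then obtained in dimension three \cite{km-hadamard,fmm} and, recently, in the
plane \cite{zhang}. They are built by thickening subsets of finite groups into
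unions of cubes.

The positive results in Euclidean space impose geometric simplicity. On the
line, spectral unions of two, three, and four intervals tile, by work of
\L aba \cite{laba}, Shi \cite{shi}, and Bell \cite{bell}, respectively. In
higher dimensions the central result is the theorem of Lev and Matolcsi
\cite{lev-matolcsi} that the conjecture holds for all convex bodies. It was
preceded by the cases of planar convex domains \cite{ikt} and of convex
polytopes in $\R^3$ \cite{greenfeld-lev}. For the unit cube the connection is
closer still, since its spectra are exactly its tiling sets
\cite{lrw,iosevich-pedersen}.

This leaves the question of how much geometry the conjecture needs. Greenfeld
and Kolountzakis \cite{greenfeld-kolountzakis} showed that connectedness is
not enough in high dimensions. One could still hope for a theorem covering
contractible domains, or star-shaped domains, or at least domains that are
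nearly convex. Our main result rules out all of these.

\begin{theorem}\label{thm:main}
Let $d\ge6$ and $C=[-\frac12,\frac12]^d$. There are smooth vector fields
$V_1,V_2$ on $\R^d$, bounded together with all their derivatives, such that
for every sufficiently small $\varepsilon>0$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $(\id+\varepsilon V_1)(C)$ is spectral and does not tile;
\item $(\id+\varepsilon V_2)(C)$ tiles and is not spectral.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:star}
Let $d\ge6$ and $0<\delta<1$. Each direction of Fuglede's conjecture fails for
the closure $\Omega$ of a Lipschitz domain such that $\Omega$ is homeomorphic
to a closed ball, satisfies $(1-\delta)C\subset\Omega\subset(1+\delta)C$, and
is star-shaped with respect to every point of $(1-\delta)C$.
\end{corollary}

Theorem~\ref{thm:main} follows from an exact criterion. Let $d=j+k$, where
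$j\ge2$ and $k\ge1$, and put $\T=\R/\Z$. In Section~\ref{sec:notation} we fix
a lattice $L\subset\R^j$ along which the $j$-dimensional cube tiles like a
brick wall. A \emph{contact vector} is an element of $L$ with one coordinate
equal to $1$ and all other coordinates in $(-1,1)$. A \emph{pattern} is a
finite list of triples $(v_i,n_i,\psi_i)$, where the $v_i$ are distinct
contact vectors, $n_i\in\Z^k\setminus\{0\}$, and $\psi_i\in\T$. Each pattern
determines a vector field $V$ by the explicit formula \eqref{eq:V}.

\begin{theorem}\label{thm:criterion}
Fix a pattern, let $\varepsilon>0$ be sufficiently small, and put
$\Omega=(\id+\varepsilon V)(C)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Omega$ tiles if and only if there is a function $t:L\to\T^k$ such that
\begin{equation}\label{eq:T}
   n_i\cdot\bigl(t(m+v_i)-t(m)\bigr)\equiv\psi_i\pmod1
   \qquad\text{for all $i$ and all }m\in L.\tag{T}
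\end{equation}
\item $\Omega$ is spectral if and only if there is a function
$\alpha:\Z^k\to\R^j$ such that
\begin{equation}\label{eq:S}
   v_i\cdot\bigl(\alpha(w+n_i)-\alpha(w)\bigr)\equiv\psi_i\pmod1
   \qquad\text{for all $i$ and all }w\in\Z^k.\tag{S}
\end{equation}
\end{enumerate}
\end{theorem}

The two systems differ only by an exchange of the roles of $v_i$ and $n_i$.
On this family of domains, Fuglede's conjecture says that the exchange
preserves solvability. Two patterns, with seven and six entries, show that it
does not.

\paragraph{Contributions and relation to previous work.}
As far as we know, no contractible counterexample to either direction was
previously available in any dimension. The closest results are the connected
counterexamples of \cite{greenfeld-kolountzakis} and the study of near-cubic
sets by Kolountzakis and \L aba \cite{kolountzakis-laba}. The latter paper
shows that a tile close to an interval or a square admits a lattice tiling,
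and that this is false in dimension three.

Several ingredients are borrowed. Forcing the relative position of tiles by
bumps and dents is a standard device, and the encoding of functional equations
by tiles was developed by Greenfeld and Tao \cite{greenfeld-tao}. Spectra of
the cube made of independently shifted layers appear in
\cite{jorgensen-pedersen}. Our completeness argument is that of Kolountzakis
\cite{kolountzakis-packing}. The construction of a weak tiling from the
autocorrelation of a spectrum is due to Lev and Matolcsi \cite{lev-matolcsi}.
The two parity contradictions in Section~\ref{sec:completion} are adapted from
the Mermin--Peres magic square \cite{mermin,peres}, in its form as a system on
the graph $K_{3,3}$ \cite{arkhipov}. What is new is
Theorem~\ref{thm:criterion}, together with the observation that this parity
obstruction separates \eqref{eq:T} from \eqref{eq:S}.

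\paragraph{Idea of the proof.}
In the treatment of three intervals in \cite{shi}, a spectrum is encoded by a
unitary matrix coupling the left endpoints to the right endpoints, and this
matrix turns out to be rigid enough to force a tiling. We use the extra
freedom that boundary unitaries have in higher dimensions.

Stack copies of the cube along $\Z^k$ to form columns, and arrange the columns
along $L$. On the wall between two columns that differ by $v_i$, draw a small
ripple of frequency $n_i$, with a phase difference $\psi_i$ between the two
opposite sides of the cube. In a tiling, the two sides must be matched by a
translation of $\T^k$, which leads to \eqref{eq:T}. A spectrum needs less. The
sides may be matched by any unitary Fourier multiplier on $L^2(\T^k)$ that
conjugates the ripple as such a translation would, which leads to
\eqref{eq:S}.

The main work is to show that no other tilings or spectra can help. For
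spectra the argument runs
\[
 \Lambda\longrightarrow\text{weak tiling}
 \longrightarrow\text{matching of curved patches}
 \longrightarrow\text{support of the autocorrelation}
 \longrightarrow\eqref{eq:S}.
\]
No periodicity is assumed of the tiling or of the spectrum.

\paragraph{Organization of the paper.}
The deformed cube is defined in Section~\ref{sec:notation}.
Section~\ref{sec:sufficiency} builds tilings and spectra from solutions of the
two systems. The converse implications are proved in
Section~\ref{sec:contact} for tilings and in
Section~\ref{sec:autocorrelation} for spectra. Section~\ref{sec:planar} shows
that the systems are equivalent when $j=2$, and Section~\ref{sec:completion}
gives the patterns that separate them. Section~\ref{sec:limitations} proves
Corollary~\ref{cor:star} and states what is left open.

\section{Notation and the deformed cube}\label{sec:notation}

We use the Fourier transform $\widehat f(\xi)=\int f(z)\ee(-\xi\cdot z)\,dz$.
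All congruences are modulo $1$. Points of $\R^d$ are written
$z=(x,y)\in\R^j\times\R^k$, and
\[
   P=[-\tfrac12,\tfrac12]^j,\qquad Q=[-\tfrac12,\tfrac12]^k,\qquad
   C=P\times Q.
\]
The standard bases of $\R^j$ and $\R^k$ are $\be_1,\ldots,\be_j$ and
$\bu_1,\ldots,\bu_k$. We also regard these as vectors in $\R^d$.

\subsection{The brick lattice}

Let $L$ be the lattice with basis
\[
   b_a=\be_a-\frac1j\sum_{c>a}\be_c\qquad(1\le a\le j).
\]
This basis is triangular with unit diagonal, so $P$ tiles $\R^j$ along $L$.
Hence the dual lattice $L^*$, and each of its translates, is a spectrum of
$P$.

For every nonempty $S\subset\{1,\ldots,j\}$, the sum $\sum_{a\in S}b_a$ is a
contact vector. Indeed, its coordinate with index $\min S$ equals $1$, and the
earlier coordinates vanish. For $c>\min S$, its $c$th coordinate is
\[
   \1_S(c)-\frac{\#\{a\in S:a<c\}}j\in(-1,1).
\]

\subsection{The deformation}

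Fix a pattern. Let $a(i)$ be the index of the coordinate of $v_i$ that equals
$1$. The points $\pm v_i/2$ are distinct and lie in the relative interiors of
the facets $x_{a(i)}=\pm\frac12$ of $P$. Choose $0<r<\frac14$ so small that
the following conditions hold:
\begin{enumerate}[label=\textup{(\alph*)}]
\item the closed balls of radius $r$ in $\R^j$ about $0$ and the points
$\pm v_i/2$ are pairwise disjoint;
\item each ball about a point $\pm v_i/2$ meets only one of the hyperplanes
$x_a=\pm\frac12$;
\item some open ball $D\subset P$ misses all of these balls.
\end{enumerate}
Choose also pairwise distinct radii $r_i\in(0,r)$. For $s>0$ and a vector
$\omega$ of any dimension, put
\[
   \rho_s(\omega)=
   \begin{cases}
   \exp\bigl(-1/(s^2-|\omega|^2)\bigr),&|\omega|<s,\\
   0,&|\omega|\ge s.
   \end{cases}
\]
Define
\begin{equation}\label{eq:V}
\begin{aligned}
 V(x,y)={}&\sum_i\Bigl[\rho_{r_i}\bigl(x-\tfrac{v_i}2\bigr)
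      \cos2\pi(n_i\cdot y-\psi_i)
     +\rho_{r_i}\bigl(x+\tfrac{v_i}2\bigr)\cos2\pi(n_i\cdot y)\Bigr]\be_{a(i)}\\
   &+\sum_{l=1}^k\Bigl[\rho_r\bigl(x,y-\tfrac{\bu_l}2\bigr)
     +\rho_r\bigl(x,y+\tfrac{\bu_l}2\bigr)\Bigr]\bu_l.
\end{aligned}
\end{equation}
We call the terms in the first line \emph{ripples} and those in the second
line \emph{bumps}. For small $\varepsilon>0$, the map
$\Psi=\id+\varepsilon V$ is a diffeomorphism of $\R^d$. Put $\Omega=\Psi(C)$.
Since $V$ vanishes on $D\times Q$, we have $D\times Q\subset\Omega$.

The ripples and bumps have disjoint supports. On each support, $\Psi$ changes
a single coordinate, and does so increasingly. Its effect on $C$ is therefore
to replace a piece of one facet by a graph. When an index $a$ is understood, a
prime will denote deletion of the $a$th coordinate. The image of the facet
$x_a=\pm\frac12$ is the graph $x_a=\pm\frac12+\varepsilon H_a^\pm(x',y)$ over
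$[-\frac12,\frac12]^{j-1}\times Q$, where
\begin{equation}\label{eq:H}
\begin{aligned}
 H_a^+(x',y)&=\sum_{i:\,a(i)=a}\rho_{r_i}\bigl(x'-\tfrac{v_i'}2\bigr)
       \cos2\pi(n_i\cdot y-\psi_i),\\
 H_a^-(x',y)&=\sum_{i:\,a(i)=a}\rho_{r_i}\bigl(x'+\tfrac{v_i'}2\bigr)
       \cos2\pi(n_i\cdot y).
\end{aligned}
\end{equation}
For each $x'$, at most one amplitude in each sum is nonzero. The image of the
facet $y_l=\pm\frac12$ is contained in the graph
$y_l=\pm\frac12+\varepsilon\rho_r(\omega)$, where $\omega\in\R^{d-1}$ lists
the other coordinates.

A boundary point of $\Omega$ is \emph{regular} if it is the image of a point
in the relative interior of a facet. From now on, $\varepsilon>0$ is so small
that the outer normal at each regular point makes an angle less than $\pi/4$
with the outer normal of the original facet. Two regular points with opposite
normals then come from opposite facets of $C$.

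We also need a formula for the indicator function. With $a=a(i)$, set
\[
 \chi_i(x,\theta)=\1_{\{x_a\le\varepsilon\rho_{r_i}(x')\cos2\pi\theta\}}
                  -\1_{\{x_a\le0\}},
 \qquad
 \beta_l(z)=\1_{\{y_l\le\varepsilon\rho_r(\omega)\}}-\1_{\{y_l\le0\}}.
\]
These functions have bounded support in $x$ and in $z$, respectively. The
description by graphs gives, almost everywhere,
\begin{equation}\label{eq:indicator}
 \1_\Omega(z)=\1_Q(y)W(x,y)
   +\sum_{l=1}^k\Bigl[\beta_l\bigl(z-\tfrac{\bu_l}2\bigr)
                    -\beta_l\bigl(z+\tfrac{\bu_l}2\bigr)\Bigr],
\end{equation}
where
\begin{equation}\label{eq:W}
 W(x,y)=\1_P(x)+\sum_i\Bigl[
     \chi_i\bigl(x-\tfrac{v_i}2,\ n_i\cdot y-\psi_i\bigr)
    -\chi_i\bigl(x+\tfrac{v_i}2,\ n_i\cdot y\bigr)\Bigr].
\end{equation}
The function $W$ is $\Z^k$-periodic in $y$. The integral of
$\chi_i(\cdot,\theta)$ is a constant multiple of $\cos2\pi\theta$, and
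$n_i\ne0$. Integrating \eqref{eq:indicator} therefore gives $|\Omega|=1$.

\section{Tilings and spectra from the two systems}\label{sec:sufficiency}

Both constructions in this section rest on cancellation between the paired
terms in \eqref{eq:indicator} and \eqref{eq:W}. For a tiling the terms cancel
pointwise. For a spectrum they cancel after taking Fourier transforms.

\begin{proposition}\label{prop:T-tiles}
If $t$ solves \eqref{eq:T}, then $\Omega$ tiles with translation set
\[
   T=\{(m,s)\in L\times\R^k:\ s+\Z^k=t(m)\}.
\]
\end{proposition}

\begin{proof}
Sum \eqref{eq:indicator} over translations by $\{0\}\times\Z^k$. The bump
terms cancel, and the result is $W$. Hence the sum of all $T$-translates of
$\1_\Omega$ is the locally finite sum
\[
   \sum_{m\in L}W\bigl(x-m,\,y-t(m)\bigr).
\]
The terms $\1_P(x-m)$ add up to $1$ almost everywhere. The positive $i$th term
belonging to $m$ and the negative $i$th term belonging to $m+v_i$ contribute
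\[
 \chi_i\bigl(x-m-\tfrac{v_i}2,\ n_i\cdot(y-t(m))-\psi_i\bigr)
 -\chi_i\bigl(x-m-\tfrac{v_i}2,\ n_i\cdot(y-t(m+v_i))\bigr).
\]
This is zero by \eqref{eq:T}.
\end{proof}

\begin{proposition}\label{prop:S-spectral}
If $\alpha$ solves \eqref{eq:S}, then
\[
   \Lambda=\{(\ell-\alpha(w),\,w):\ \ell\in L^*,\ w\in\Z^k\}
\]
is a spectrum of $\Omega$.
\end{proposition}

\begin{proof}
The set $\Z^k$ is a spectrum of $Q$, and each $L^*-\alpha(w)$ is a spectrum of
$P$. Thus $\Lambda$ is a spectrum of $C$.

\emph{Orthogonality.}
We show that $\widehat{\1_\Omega}=\widehat{\1_C}$ on $\Lambda-\Lambda$. Let
$(\zeta,w)\in\Lambda-\Lambda$. Since $w\in\Z^k$, the Fourier transforms of the
paired bump terms cancel at $(\zeta,w)$. For the $i$th pair of ripples, expand
the smooth periodic function
\[
   \theta\longmapsto\int_{\R^j}\chi_i(x,\theta)\ee(-\zeta\cdot x)\,dx
   =\sum_{c\in\Z}A_c\,\ee(c\theta).
\]
The contribution of this pair to $\widehat{\1_\Omega}(\zeta,w)$ is
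\begin{equation}\label{eq:ripple-transform}
   \ee\bigl(\tfrac12\zeta\cdot v_i\bigr)
   \sum_{c\in\Z}A_c\bigl(\ee(-\zeta\cdot v_i-c\psi_i)-1\bigr)
   \int_Q\ee\bigl((cn_i-w)\cdot y\bigr)\,dy.
\end{equation}
The last integral vanishes unless $w=cn_i$. In that case
\[
   \zeta\in L^*-\bigl(\alpha(w_0+cn_i)-\alpha(w_0)\bigr)
\]
for some $w_0\in\Z^k$, and repeated use of \eqref{eq:S} gives
$\zeta\cdot v_i\equiv-c\psi_i$. So every term of
\eqref{eq:ripple-transform} is zero. It follows that the functions
$e_\lambda$, $\lambda\in\Lambda$, are orthonormal in $L^2(\Omega)$.

\emph{Completeness.}
We argue as in \cite{kolountzakis-packing}. Put $f=|\widehat{\1_\Omega}|^2$
and $g=|\widehat{\1_C}|^2$, so that $\int f=\int g=1$. Bessel's inequality on
$\Omega$ and Parseval's identity on $C$ give
\[
   F(\xi):=\sum_{\lambda\in\Lambda}f(\xi-\lambda)\le1,
   \qquad
   \sum_{\lambda\in\Lambda}g(\xi-\lambda)=1.
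\]
By Tonelli's theorem, $F*g=f*1=1$, and hence $(1-F)*g=0$. As $g>0$ almost
everywhere, $F=1$ almost everywhere. Thus, for almost every $\xi$, the
function $e_\xi$ lies in the closed span of the $e_\lambda$. A function in
$L^2(\Omega)$ orthogonal to this span has Fourier transform zero almost
everywhere, and so it vanishes.
\end{proof}

\section{Contact rigidity}\label{sec:contact}

We now show that the curved parts of $\partial\Omega$ can be matched only in
the intended way. To treat tilings and spectra together, we use a notion from
\cite{lev-matolcsi}. A \emph{weak tiling measure} for $\Omega$ is a positive,
locally finite Borel measure $\nu$ with
\begin{equation}\label{e:weak}
   \1_\Omega*\nu=1-\1_\Omega\qquad\text{almost everywhere}.
\end{equation}
Integrating \eqref{e:weak} over $\Omega$ gives
$\int|\Omega\cap(\Omega+t)|\,d\nu(t)=0$. The integrand is continuous, so
\begin{equation}\label{eq:disjoint}
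   |\Omega\cap(\Omega+t)|=0\qquad(t\in\supp\nu).
\end{equation}

Let $\sigma$ denote $(d-1)$-dimensional Hausdorff measure. Given a relatively
open set $S$ of regular boundary points and $t\in\R^d$, let $S_t$ consist of
those $z\in S$ for which $z-t$ is a regular boundary point whose normal is
opposite to the normal at $z$.

\begin{lemma}\label{lem:contact}
Let $\nu$ be a weak tiling measure for $\Omega$. For $\sigma$-almost every
$z\in S$,
\[
   \nu\{t:\ z\in S_t\ \text{and}\ \sigma(S_t)>0\}=1.
\]
\end{lemma}

\begin{proof}
The set $N$ of non-regular boundary points is $\sigma$-null. By Fubini's
theorem, $\nu(z-N)=0$ for $\sigma$-almost every $z\in S$. Fix such a point and
average \eqref{e:weak} over the ball $B=B(z,\delta)$:
\begin{equation}\label{eq:average}
   \int\frac{|(\Omega+t)\cap B|}{|B|}\,d\nu(t)
   =\frac{|B\setminus\Omega|}{|B|}.
\end{equation}
The right-hand side tends to $\frac12$ as $\delta\to0$.

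Consider $t\in\supp\nu$ with $z-t\notin N$. By \eqref{eq:disjoint}, $z-t$ is
not an interior point of $\Omega$. If $z-t\notin\Omega$, the integrand in
\eqref{eq:average} tends to $0$. Otherwise $z-t$ is a regular boundary point,
and the integrand tends to $\frac12$. In this last case the normals at $z$ and
$z-t$ are opposite. If they were not, the tangent half-spaces of $\Omega$ and
$\Omega+t$ at $z$ would share an open cone, contrary to \eqref{eq:disjoint}.
Dominated convergence now gives $\nu\{t:z\in S_t\}=1$.

Finally, a second application of Fubini's theorem gives
\[
   \int_S\nu\{t:\ z\in S_t,\ \sigma(S_t)=0\}\,d\sigma(z)=0.
\]
The translations with $\sigma(S_t)=0$ can therefore be discarded for almost
every $z$.
\end{proof}

The intended translations across the $i$th ripple form the set
\[
   Z_i=\{(v_i,s):\ s\in\R^k,\ n_i\cdot s\equiv\psi_i\}.
\]

\begin{proposition}\label{prop:rigidity}
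Every weak tiling measure $\nu$ for $\Omega$ has the following properties, for
both choices of sign:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\nu(\{\pm\bu_l\})\ge1$ for $1\le l\le k$;
\item for every $i$ and almost every $y\in Q$,
\[
   \nu\{(\tau,s)\in\pm Z_i:\ y-s\in Q\}\ge1.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We treat the plus sign. For the minus sign, exchange the two opposite facets
throughout.

\emph{Proof of \textup{(i)}.}
Let $S$ be the graph $y_l=\frac12+\varepsilon\rho_r(\omega)$ over
$|\omega|<r$, and suppose that $\sigma(S_t)>0$. For $z\in S_t$, the point
$z-t$ lies on the image of the facet $y_l=-\frac12$. Let $h$ be the
$y_l$-coordinate of $t$, and let $\omega_0$ list its other coordinates. Then
\[
   1+\varepsilon\rho_r(\omega)=h+\varepsilon\rho_r(\omega-\omega_0)
\]
on a subset of $\{|\omega|<r\}$ of positive measure. Smooth functions that
agree on a set have equal gradients at almost every point of that set. For
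$0<|\omega|<r$, the vector $\nabla\rho_r(\omega)$ is a nonzero multiple of
$\omega$, while $\nabla\rho_r(\omega-\omega_0)$ is a multiple of
$\omega-\omega_0$. If $\omega_0\ne0$, equality would confine $\omega$ to the
line $\R\omega_0$, which is null because $d-1\ge2$. Hence $\omega_0=0$ and
$h=1$, that is, $t=\bu_l$. Lemma~\ref{lem:contact} gives (i).

\emph{Proof of \textup{(ii)}.}
Put $a=a(i)$. Let $S$ be the graph $x_a=\frac12+\varepsilon H_a^+(x',y)$ over
the set where $|x'-v_i'/2|<r_i$ and $y$ is interior to $Q$. Suppose that
$\sigma(S_t)>0$, and write $t=(\tau,s)$. For $z=(x,y)\in S_t$, the point $z-t$
lies on the image of the facet $x_a=-\frac12$. Consequently $y-s\in Q$, and
\begin{equation}\label{eq:matching}
 1+\varepsilon\rho_{r_i}\bigl(x'-\tfrac{v_i'}2\bigr)\cos2\pi(n_i\cdot y-\psi_i)
 =\tau_a+\varepsilon H_a^-(x'-\tau',\,y-s).
\end{equation}
For $x'$ in a set $E$ of positive measure, this equation holds on a set of $y$
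of positive measure. Both sides are trigonometric polynomials in $y$, so for
$x'\in E$ it holds for all $y\in\R^k$. Comparing mean values gives
$\tau_a=1$.

The left-hand side is not constant in $y$. Hence, for each $x'\in E$, exactly
one term of $H_a^-$ in \eqref{eq:H} is present. After replacing $E$ by a
subset of positive measure, we may assume that its index $p$ does not depend
on $x'$. Equality of the two positive amplitudes means that
\[
   r_i^2-\bigl|x'-\tfrac{v_i'}2\bigr|^2
   =r_p^2-\bigl|x'-\tau'+\tfrac{v_p'}2\bigr|^2
   \qquad(x'\in E).
\]
The difference of the two sides is affine in $x'$, so it vanishes identically.
Thus $\tau'=(v_i'+v_p')/2$ and $r_p=r_i$. The radii are distinct, so $p=i$ and
$\tau=v_i$. Equation \eqref{eq:matching} now becomes
\[
   \cos2\pi(n_i\cdot y-\psi_i)=\cos2\pi(n_i\cdot y-n_i\cdot s)
   \qquad(y\in\R^k),
\]
which gives $n_i\cdot s\equiv\psi_i$. Therefore $t\in Z_i$, and
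Lemma~\ref{lem:contact} gives (ii).
\end{proof}

For a genuine tiling, this proposition locates the neighbors of every tile.

\begin{proposition}\label{prop:tiles-T}
If $\Omega$ tiles, then \eqref{eq:T} has a solution.
\end{proposition}

\begin{proof}
Let $T$ be a tiling set containing $0$. It is locally finite because $\Omega$
contains a ball. For each $t_0\in T$, the measure
$\sum_{t\in T\setminus\{t_0\}}\delta_{t-t_0}$ is a weak tiling measure.
Proposition~\ref{prop:rigidity}(i) therefore shows that $T$ is invariant under
$\{0\}\times\Z^k$.

For $x\in\R^j$, put $T_x=\{s:(x,s)\in T\}$. This set is empty or a single
coset of $\Z^k$. Indeed, two different cosets would contain points $s\ne s'$
with $s-s'\in(-1,1)^k$, and the corresponding translates of $D\times Q$ would
overlap in positive measure.

By Proposition~\ref{prop:rigidity}(ii), if $T_x$ is nonempty, then so are
$T_{x+v_i}$ and $T_{x-v_i}$, and
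\[
   n_i\cdot(T_{x+v_i}-T_x)\equiv\psi_i.
\]
Thus $t(m)=T_m$ defines a solution of \eqref{eq:T} on the subgroup $L_0$
generated by the $v_i$. To extend it to $L$, choose a representative $c$ of
each coset of $L_0$, and set $t(c+m)=T_m$ for $m\in L_0$.
\end{proof}

\section{The autocorrelation of a spectrum}\label{sec:autocorrelation}

Throughout this section, $\Lambda$ is an arbitrary spectrum of $\Omega$. Every
tile has a weak tiling measure, so the existence of one cannot be enough to
imply \eqref{eq:S}. We will use the particular measure produced by $\Lambda$
to obtain exact relations among limits of differences of points of $\Lambda$.

\subsection{The limiting measures}

Since $\widehat{\1_\Omega}$ is continuous and nonzero at the origin,
orthogonality implies that $\Lambda$ is uniformly discrete. Call a nonzero
function $f\in L^2(\Omega)$ \emph{admissible} if
\[
   |\widehat f(\xi)|\le A\prod_{a=1}^d(1+|\xi_a|)^{-1}
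\]
for some constant $A$. Parseval's identity, applied to $fe_\xi$, reads
\begin{equation}\label{eq:parseval}
   \sum_{\mu\in\Lambda}|\widehat f(\mu-\xi)|^2=\|f\|_2^2
   \qquad(\xi\in\R^d).
\end{equation}
If $f$ is admissible, uniform discreteness shows that the sum of the terms
with $|\mu-\xi|>R$ tends to zero as $R\to\infty$, uniformly in $\xi$. Hence
there are $R_f,c_f>0$ with the following property:
\begin{equation}\label{eq:nearby}
 \text{for every $\xi$, some $\mu\in\Lambda$ has }
 |\mu-\xi|\le R_f\ \text{ and }\ |\widehat f(\mu-\xi)|\ge c_f.
\end{equation}
In particular, $\Lambda_R=\Lambda\cap B(0,R)$ has cardinality $N_R$ comparable
to $R^d$ for large $R$. Only $O(R^{d-1})=o(N_R)$ of its points lie within any
fixed distance of $\partial B(0,R)$. Define
\[
   \eta_R=\frac1{N_R}\sum_{\lambda,\mu\in\Lambda_R}\delta_{\mu-\lambda},
   \qquad
   d\gamma_R(t)=\frac1{N_R}
      \Bigl|\sum_{\lambda\in\Lambda_R}e_\lambda(t)\Bigr|^2\,dt.
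\]

The next lemma is a version of the construction in \cite{lev-matolcsi}. We
include the proof because we need the approximating measures as well as their
limits.

\begin{lemma}\label{lem:limits}
Along some sequence $R\to\infty$, the measures $\eta_R$ and $\gamma_R$
converge vaguely to positive, even, locally finite measures $\eta$ and
$\gamma$. Moreover:
\begin{enumerate}[label=\textup{(\roman*)}]
\item every bounded measurable function $f$ of compact support satisfies
\[
   \int|\widehat f|^2\,d\eta\le\ip{f*\gamma}{f};
\]
\item $\gamma=\delta_0+\nu$, where $\nu$ is a weak tiling measure for
$\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Orthonormality gives $\1_\Omega*\gamma_R=1$. Since $\Omega$ contains a ball,
the $\gamma_R$-mass of a unit cube is bounded independently of the cube and of
$R$. Uniform discreteness gives the same bound for $\eta_R$. We can therefore
pass to vague limits. Testing against continuous functions of compact support
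shows that $\1_\Omega*\gamma=1$ almost everywhere.

For $f\in C_c^\infty(\R^d)$, the identity $f*e_\xi=\widehat f(\xi)e_\xi$ gives
$\ip{f*\gamma_R}{f}=\int|\widehat f|^2\,d\eta_R$. The rapid decay of
$\widehat f$ allows passage to the limit, so (i) holds with equality for such
$f$. For general $f$, apply this equality to mollifications of $f$. The
right-hand sides converge, and Fatou's lemma applies to the left-hand sides.
This proves (i).

If $f$ is smooth and supported in the interior of $\Omega$, then
\eqref{eq:parseval}, with its uniform tails, gives
\[
   \int|\widehat f|^2\,d\eta_R
   =\frac1{N_R}\sum_{\lambda\in\Lambda_R}\sum_{\mu\in\Lambda_R}
      |\widehat f(\mu-\lambda)|^2\longrightarrow\|f\|_2^2.
\]
Hence $\int\ip{f(\cdot-t)}{f}\,d\gamma(t)=\|f\|_2^2$. Take $f\ge0$ with
$\|f\|_2=1$, and shrink its support to a point. The integrand is at most $1$,
equals $1$ at $t=0$, and has support shrinking to $\{0\}$. Thus
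$\gamma(\{0\})=1$, and (ii) follows.
\end{proof}

\subsection{The support of the autocorrelation}

Fix a ball $D$ as in Section~\ref{sec:notation}. For $\varphi\in C_c^\infty(D)$,
$\varphi\ne0$, and $w\in\Z^k$, put
\begin{equation}\label{eq:test}
   f_w(x,y)=\varphi(x)\,\ee(w\cdot y)\,\1_Q(y).
\end{equation}
This function is admissible. For $w'\in\Z^k$, the value
$\widehat{f_w}(\zeta,w')$ equals $\widehat\varphi(\zeta)$ if $w'=w$, and is
zero otherwise.

\begin{proposition}\label{prop:support}
The support of $\eta$ is contained in $\R^j\times\Z^k$. Moreover,
\[
   (\zeta,n_i)\in\supp\eta
   \quad\Longrightarrow\quad
   \zeta\cdot v_i\equiv-\psi_i.
\]
\end{proposition}

\begin{proof}
Put $E=D\times Q$, and let $f$ be bounded, measurable, and zero outside $E$.
Since $\1_\Omega*\nu=0$ almost everywhere on $\Omega$, we have $f*\gamma=f$
almost everywhere on $E$. Suppose that, for some $t\in\R^d$ and some complex
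number $c$ of modulus one,
\begin{equation}\label{eq:transport}
   f*\gamma=c\,f(\cdot-t)\qquad\text{almost everywhere on }E+t.
\end{equation}
Let $g=f-c\,f(\cdot-t)$. As $\gamma$ is real and even,
\[
   \ip{g*\gamma}{g}
   =2\|f\|_2^2-2\operatorname{Re}\ip{f*\gamma}{c\,f(\cdot-t)}=0.
\]
By Lemma~\ref{lem:limits}(i), the continuous function $\widehat g$ vanishes on
$\supp\eta$. In other words,
\begin{equation}\label{eq:vanishing}
   \widehat f(\xi)\bigl(1-c\,\ee(-\xi\cdot t)\bigr)=0
   \qquad(\xi\in\supp\eta).
\end{equation}
We verify \eqref{eq:transport} in two cases. Both use the inequality
$\1_E*\gamma\le1$, which holds almost everywhere.

First take $t=\bu_l$. By Proposition~\ref{prop:rigidity}(i), the atom of
$\gamma$ at $\bu_l$ contributes at least $1$ to $\1_E*\gamma$ on $E+\bu_l$. So
this atom has mass exactly $1$, and the rest of $\gamma$ contributes nothing
there. Hence \eqref{eq:transport} holds with $c=1$ for every $f$. Given
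$\xi\in\supp\eta$, we can choose $f$ with $\widehat f(\xi)\ne0$, and
\eqref{eq:vanishing} gives $\xi\cdot\bu_l\in\Z$.

Next take $t=(v_i,0)$ and $f=f_{n_i}$. By
Proposition~\ref{prop:rigidity}(ii), the restriction of $\gamma$ to $Z_i$
contributes at least $1$ to $\1_E*\gamma$ almost everywhere on $E+t$. Again
the contribution is exactly $1$, and the rest of $\gamma$ contributes nothing.
For almost every $(x,y)\in E+t$, it follows that
\[
\begin{aligned}
 (f*\gamma)(x,y)
 &=\varphi(x-v_i)\int_{Z_i}\ee\bigl(n_i\cdot(y-s)\bigr)\1_Q(y-s)\,
     d\gamma(\tau,s)\\
 &=\ee(-\psi_i)\,f(x-v_i,y).
\end{aligned}
\]
This is \eqref{eq:transport} with $c=\ee(-\psi_i)$. Given
$\xi=(\zeta,n_i)\in\supp\eta$, choose $\varphi$ with
$\widehat\varphi(\zeta)\ne0$. Then \eqref{eq:vanishing} gives
$\zeta\cdot v_i\equiv-\psi_i$.
\end{proof}

\subsection{Extracting a solution}

The measure $\eta$ describes $\Lambda$ only on average. To obtain all the
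equations of \eqref{eq:S} simultaneously, we select large parts of $\Lambda$
in which no pair is exceptional.

\begin{proposition}\label{prop:spectral-S}
If $\Omega$ is spectral, then \eqref{eq:S} has a solution.
\end{proposition}

\begin{proof}
Put $\Sigma=\supp\eta$, and fix an integer $m\ge1$. The compact set
\[
   K_m=\{\xi:\ |\xi|\le2m,\ \dist(\xi,\Sigma)\ge1/m\}
\]
is $\eta$-null. Hence $\eta_R(K_m)\to0$ along the sequence chosen in
Lemma~\ref{lem:limits}. Call $\lambda\in\Lambda_R$ \emph{exceptional} if
$\mu-\lambda\in K_m$ for some $\mu\in\Lambda_R$. There are $o(N_R)$
exceptional points. By uniform discreteness, only $o(N_R)$ points of
$\Lambda_R$ lie within distance $m$ of an exceptional point or of
$\partial B(0,R)$. For large $R$ we can therefore choose another point
$\lambda_m\in\Lambda_R$. It satisfies
\begin{equation}\label{eq:good}
   \dist(\mu-\mu',\Sigma)<1/m
   \qquad\text{for all }\mu,\mu'\in\Lambda\cap B(\lambda_m,m).
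\end{equation}

Fix $\varphi$ in \eqref{eq:test}. For each $w\in\Z^k$, property
\eqref{eq:nearby} provides $\mu_{m,w}\in\Lambda$ with
\[
   |\mu_{m,w}-\lambda_m|\le R_{f_w},
   \qquad
   |\widehat{f_w}(\mu_{m,w}-\lambda_m)|\ge c_{f_w}.
\]
Pass to a diagonal subsequence of $m$ along which
$\mu_{m,w}-\lambda_m$ converges to a limit $\xi_w$ for every $w$. By
\eqref{eq:good}, all the points $\xi_w$ and all their differences belong to
$\Sigma$.

Proposition~\ref{prop:support} gives $\xi_w\in\R^j\times\Z^k$. Since
$\widehat{f_w}(\xi_w)\ne0$, the second component of $\xi_w$ is $w$. Write
$\xi_w=(-\alpha(w),w)$. Then
\[
   \bigl(\alpha(w)-\alpha(w+n_i),\ n_i\bigr)=\xi_{w+n_i}-\xi_w\in\Sigma,
\]
and the second assertion of Proposition~\ref{prop:support} is exactly
\eqref{eq:S}.
\end{proof}

Propositions~\ref{prop:T-tiles}, \ref{prop:S-spectral}, \ref{prop:tiles-T},
and \ref{prop:spectral-S} together prove Theorem~\ref{thm:criterion}.

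\section{A planar base as a warm-up}\label{sec:planar}

The lattice case of Fuglede's conjecture has a simple counterpart for our
systems. Suppose that \eqref{eq:T} has a linear solution
\[
   t\Bigl(\sum_am_ab_a\Bigr)=\sum_am_as_a+\Z^k,
   \qquad s_a\in\R^k.
\]
Define $\alpha$ by $b_a\cdot\alpha(w)=s_a\cdot w$. Then
$v_i\cdot\alpha(n_i)\equiv n_i\cdot t(v_i)$, so $\alpha$ solves \eqref{eq:S}.
When $j=2$ there are only three contact vectors, and linear solutions are
always enough.

\begin{proposition}\label{prop:planar}
If $j=2$, then $\Omega$ is spectral if and only if it tiles.
\end{proposition}

\begin{proof}
It suffices to show that solvability of either system gives a linear solution
of \eqref{eq:T}. The contact vectors are $v_1=b_1$, $v_2=b_2$, and
$v_3=b_1+b_2$. A linear solution amounts to a homomorphism
$\Z^k\oplus\Z^k\to\T$ that sends $(n_1,0)$, $(0,n_2)$, and $(n_3,n_3)$ to
$\psi_1$, $\psi_2$, and $\psi_3$. Since $\T$ is divisible, such a homomorphism
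exists provided that these values respect every integer relation among the
three vectors.

If the pattern has fewer than three entries, there is no relation. Otherwise a
relation has the form $c_1n_1=c_2n_2=c_3n_3=w$, and we must check that
$c_1\psi_1+c_2\psi_2\equiv c_3\psi_3$. Given a solution of \eqref{eq:T}, this
follows by pairing $w$ with
\[
   \bigl(t(v_1)-t(0)\bigr)+\bigl(t(v_3)-t(v_1)\bigr)=t(v_3)-t(0).
\]
Given a solution of \eqref{eq:S}, it follows from
$c_i\psi_i\equiv v_i\cdot(\alpha(w)-\alpha(0))$ and $v_1+v_2=v_3$.
\end{proof}

\section{Completion in dimensions six and higher}\label{sec:completion}

We now give two patterns for which one system has a quadratic solution and the
other has no solution. In each case the contradiction uses nine equations at
six points, arranged as the edges and vertices of $K_{3,3}$. We write
$\alpha_a(w)=b_a\cdot\alpha(w)$. Since the $b_a$ form a basis, the real
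functions $\alpha_a$ can be prescribed freely.

\subsection{A spectral deformation that does not tile}

Take $j=4$ and $k=d-4\ge2$. The following table defines the pattern. Only the
first two coordinates of $n_i$ are shown; the others are zero.
\[
\begin{array}{c|c|c|c}
 i&v_i&n_i&\psi_i\\ \hline
 1&b_1&(1,0)&0\\
 2&b_2&(0,1)&0\\
 3&b_3&(2,0)&0\\
 4&b_4&(1,1)&0\\
 5&b_1+b_2+b_4&(1,-1)&0\\
 6&b_1+b_3+b_4&(1,-1)&0\\
 7&b_2+b_3+b_4&(1,1)&1/2
\end{array}
\]

\begin{lemma}\label{lem:first-pattern}
For this pattern, \eqref{eq:S} has a solution and \eqref{eq:T} has none.
\end{lemma}

\begin{proof}
Let $p,q$ be the first two coordinates of $w$, and put
\[
   \alpha_1=\frac{q^2}4,\qquad
   \alpha_2=\alpha_3=\frac{p^2}4,\qquad
   \alpha_4=-\frac{(p-q)^2}8.
\]
The increments required in rows $1$, $2$, and $4$ are zero. The increment in
row $3$ is the integer $p+1$. For rows $5$ and $6$, we have
\[
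   \alpha_1+\alpha_2+\alpha_4=\alpha_1+\alpha_3+\alpha_4=\frac{(p+q)^2}8,
\]
which is invariant under $(p,q)\mapsto(p+1,q-1)$. For row $7$,
\[
   \alpha_2+\alpha_3+\alpha_4=\frac{p^2}2-\frac{(p-q)^2}8
\]
increases by $p+\frac12$ under $(p,q)\mapsto(p+1,q+1)$. Thus \eqref{eq:S}
holds.

Suppose that $t$ solves \eqref{eq:T}, and let $X,Y:L\to\T$ be its first two
coordinates. Rows $1$ and $2$ give
\[
   X(0)=X(b_1),\quad X(b_1+b_2)=X(b_2),\quad
   Y(0)=Y(b_2),\quad Y(b_1+b_2)=Y(b_1).
\]
Put $m=b_1+b_2+b_4$. By rows $4$ and $5$,
\[
   (X+Y)(m)=(X+Y)(b_1+b_2),
   \qquad
   (X-Y)(m)=(X-Y)(0).
\]
Adding these equations and substituting the preceding four, we obtain
\begin{equation}\label{eq:first-sum}
   2X(m)=X(b_1)+X(b_2)+Y(b_1)-Y(b_2).
\end{equation}
On the other hand, rows $6$ and $7$ give
\[
   (X-Y)(m+b_3)=(X-Y)(b_2),
   \qquad
   (X+Y)(m+b_3)=(X+Y)(b_1)+\tfrac12.
\]
Their sum, compared with \eqref{eq:first-sum}, is
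$2X(m+b_3)=2X(m)+\frac12$. This contradicts row $3$.
\end{proof}

\subsection{A tiling deformation with no spectrum}

Take $j=3$ and $k=d-3\ge3$. For each cyclic permutation $(l,p,q)$ of
$(1,2,3)$, include the two triples
\begin{equation}\label{eq:second-pattern}
   (b_l,\ \bu_l,\ 0),
   \qquad
   \bigl(b_p+b_q,\ \bu_p+\bu_q-\bu_l,\ \tfrac12\bigr).
\end{equation}
This defines a pattern with six entries.

\begin{lemma}\label{lem:second-pattern}
For this pattern, \eqref{eq:T} has a solution and \eqref{eq:S} has none.
\end{lemma}

\begin{proof}
For $m=m_1b_1+m_2b_2+m_3b_3$ and each cyclic permutation $(l,p,q)$, put
\[
   t_l(m)=\frac{m_pm_q}2+\frac{m_p^2}4.
\]
Set any remaining coordinates of $t$ equal to zero. Since $t_l$ does not
involve $m_l$, the equations for the first triple in
\eqref{eq:second-pattern} hold. For the second triple, we have
\[
   t_p+t_q-t_l
   =\frac{m_l(m_p+m_q)-m_pm_q}2+\frac{m_q^2+m_l^2-m_p^2}4.
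\]
Increasing both $m_p$ and $m_q$ by $1$ changes this expression by
\[
   m_l-\frac{m_p+m_q+1}2+\frac{m_q-m_p}2
   =m_l-m_p-\frac12\equiv\frac12.
\]
Thus \eqref{eq:T} holds.

Suppose that $\alpha$ solves \eqref{eq:S}. The triples of the first kind say
that $\alpha_l$ is invariant modulo $1$ under translation by $\bu_l$. In
particular,
\[
   (\alpha_p+\alpha_q)(\bu_p+\bu_q)\equiv\alpha_p(\bu_q)+\alpha_q(\bu_p).
\]
The equation for the second triple, at $w=\bu_l$, is therefore
\[
   \alpha_p(\bu_q)+\alpha_q(\bu_p)-\alpha_p(\bu_l)-\alpha_q(\bu_l)
   \equiv\frac12.
\]
Add these congruences over the three cyclic permutations. Each number
$\alpha_a(\bu_c)$ with $a\ne c$ occurs once with each sign. We get
$0\equiv\frac32$, a contradiction.
\end{proof}

Let $V_1$ and $V_2$ be the vector fields \eqref{eq:V} of these two patterns.
Theorem~\ref{thm:criterion} and Lemmas~\ref{lem:first-pattern} and
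\ref{lem:second-pattern} now prove Theorem~\ref{thm:main}.

\section{Consequences and limitations}\label{sec:limitations}

\paragraph{Star-shaped domains.}
We prove Corollary~\ref{cor:star}. Let $\Omega=\Psi(C)$ be either example. As
a diffeomorphic image of the cube, it is the closure of a Lipschitz domain and
is homeomorphic to a closed ball. Write $\Psi^{-1}=(g_1,\ldots,g_d)$, so that
\[
   \Omega=\{z:\ |g_a(z)|\le\tfrac12\ \text{for }1\le a\le d\}.
\]
Uniformly in $z$, the map $\Psi^{-1}$ and its derivative differ from those of
the identity by $O(\varepsilon)$. For small $\varepsilon$, this gives
$(1-\delta)C\subset\operatorname{int}\Omega$ and $\Omega\subset(1+\delta)C$.

Let $p\in(1-\delta)C$. At a point $z\in2C$ with $\pm g_a(z)=\frac12$, the
derivative of $\pm g_a$ in the direction $z-p$ is
\[
   \tfrac12\mp p_a+O(\varepsilon)\ge\tfrac\delta2+O(\varepsilon)>0.
\]
Along a ray from $p$ inside $2C$, the function $\pm g_a$ can thus cross the
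level $\frac12$ only upward. A ray that leaves $\Omega$ never returns to it,
which proves that $\Omega$ is star-shaped with respect to $p$.

\paragraph{Lattice tilings.}
A convex body that tiles also tiles along a lattice, by the theorem of Venkov
and McMullen \cite{mcmullen}. A set that tiles along a lattice is spectral
\cite{fuglede}. Consequently, the tiles in Theorem~\ref{thm:main}(ii) admit no
lattice tiling. The Venkov--McMullen theorem is therefore also unstable under
$C^\infty$-small deformations.

\paragraph{Low dimensions.}
Our results do not decide whether Fuglede's conjecture holds for small smooth
deformations of the cube, or for star-shaped domains, when $2\le d\le5$. Nor
do they bear on finite unions of intervals. Proposition~\ref{prop:planar}
shows that the present construction requires $j\ge3$, and hence cannot give a
counterexample in $\R^3$. Within the family considered here,
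Theorem~\ref{thm:criterion} reduces dimensions four and five to a comparison
of \eqref{eq:T} and \eqref{eq:S} for $(j,k)=(3,1)$, $(4,1)$, and $(3,2)$.

\end{document}
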